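\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Cb}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\inte}{int}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Singular minimizers of quasiconvex bulk energies]
{Singular minimizers of quasiconvex bulk energies\\ and nonexistence of strong solutions in brittle fracture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d<2$ we construct a smooth, strongly polyconvex integrand on $\R^{18\times2}$ with bounded second derivatives, and a smooth boundary datum on a disc, such that every minimizer of the bulk energy is singular on a set of Hausdorff dimension at least $d$. When Griffith's surface energy is added, the closure of the jump set of every minimizer has dimension at least $d$, and the problem posed over closed cracks has no solution. Hence Evans' partial regularity theorem cannot be improved by a universal dimension bound, even in the plane, and the existence theorem of De Giorgi, Carriero and Leaci does not extend to quasiconvex bulk energies.

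\medskip\noindent{\sc Keywords:} Quasiconvexity, partial regularity, singular sets, free discontinuity problems, functions of bounded variation.

\medskip\noindent{\sc 2020 Mathematics Subject Classification:} 49N60, 49J45, 49Q20, 74R10.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Quasiconvexity is the condition under which the direct method produces minimizers of a bulk energy
\begin{equation}\label{bulk}
\int_\omega W(\nabla v)\,dx,\qquad v:\omega\subset\R^n\to\R^N .
\end{equation}
What it implies about their regularity is much less understood. The standard assumptions are that, for some $c>0$,
\begin{equation}\label{hyp}
W\in C^\infty,\qquad D^2W\text{ is bounded},\qquad W-c|\cdot|^2\text{ is nonnegative and quasiconvex}.
\end{equation}
Evans \cite{E} proved that minimizers are then smooth outside a closed set of measure zero. If ``quasiconvex'' is replaced by ``convex'', this singular set is $\HH^{n-2}$-negligible, and in particular empty in the plane. Without convexity, Kristensen and Mingione \cite{KM} showed that its dimension is less than $n$ for Lipschitz minimizers. For $n=2$, higher integrability of the gradient \cite{GG} gives H\"older continuity with some exponent, and it has been a long-standing question whether minimizers can have singularities at all.

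The same gap appears in brittle fracture. In Griffith's model one minimizes
\begin{equation}\label{strong}
\int_{\omega\setminus K}W(\nabla v)\,dx+\HH^{n-1}(K)
\end{equation}
over closed cracks $K$ and maps $v$ of Sobolev class away from $K$. The weak form of this problem is to minimize
\begin{equation}\label{weak}
\int_\omega W(\nabla v)\,dx+\HH^{n-1}(S_v)
\end{equation}
over (generalized) special functions of bounded variation, $S_v$ being the jump set. It is solvable for quasiconvex $W$ thanks to Ambrosio's lower semicontinuity theorem \cite{A}. Babadjian \cite{B} gave a short proof of that theorem based on a lemma of Larsen \cite{L}, and showed that brittle thin films lead to planar energies of this type, with the same bulk density as in the theory without cracks. To recover a solution of \eqref{strong} from one of \eqref{weak}, one has to know that
\begin{equation}\label{closed}
\HH^{n-1}\big(\omega\cap\overline{S_v}\setminus S_v\big)=0 .
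\end{equation}
This was proved by De Giorgi, Carriero and Leaci \cite{DCL} for the Dirichlet energy. It was extended to other convex densities \cite{CL,FF}, to some planar polyconvex ones \cite{AFF}, and to linearized elasticity \cite{CFI,CCI,CC} (see \cite{La} for recent progress). These proofs rest on a decay estimate, valid at every point, for minimizers of the bulk energy. No such estimate was available under \eqref{hyp}.

We show that full regularity and \eqref{closed} both fail. Given $d<2$ and $\gamma>0$, Theorem \ref{main} provides an integrand satisfying \eqref{hyp}, with $n=2$, $N=18$ and $W-c|\cdot|^2$ even polyconvex, and a smooth Dirichlet datum on a disc, with three properties. First, every minimizer of \eqref{bulk} fails to be $C^{0,\gamma}$ near each point of a compact set of positive $\HH^d$ measure. Second, for every minimizer of \eqref{weak}, the closure of the jump set contains such a set. Third, \eqref{strong} has no minimizer. In dimension $n\ge3$ we obtain singular sets, and closures of cracks, of dimension arbitrarily close to $n$ (Theorem \ref{higher}).

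To our knowledge, all earlier counterexamples lie outside this setting. The singular minimizers of Ne\v cas \cite{N}, \v Sver\'ak and Yan \cite{SY}, and Mooney and Savin \cite{MoS} concern convex integrands and require $n\ge3$. The nowhere $C^1$ planar maps of M\"uller and \v Sver\'ak \cite{MS}, Sz\'ekelyhidi \cite{Sz}, and Kristensen and Taheri \cite{KT} are critical points or weak local minimizers, and by Evans' theorem they are not minimizers. Bevan's singular planar minimizers \cite{Be} concern polyconvex integrands which do not satisfy \eqref{hyp}.

As in \cite{N,SY}, we choose a map first and build the integrand around it. Our map is self-similar and is singular on a Cantor set. It need not minimize the final energy. We prove instead that a minimizer which is close to it at one scale is again close to it at the next scale. Monotonicity constraints along segments carry the shape of the map from one scale to the next. Constraints on minors make this shape rigid, and a drop in stiffness across the boundary of each cell reduces the error. The use of minors to control differences of gradients follows \v Sver\'ak \cite{Sv}, and the iteration in Lemma \ref{rigid} is close in spirit to the transition layer estimate of Ball and James \cite{BJ}. The resulting statement survives a smoothing of the integrand and, by a compactness argument modelled on \cite{DCL}, the presence of small cracks. Along one branch of each cell the elastic energy then concentrates so fast that a crack must open.

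Our integrands are not frame indifferent, and the ratio $\sup|D^2W|/c$ depends on $d$ and $\gamma$. We have not tried to lower $N$, and the cases $N=2,3$ are not addressed.

Section \ref{not} collects notation and two auxiliary results. The self-similar map is built in section \ref{map} and the energy in section \ref{energy}. Section \ref{sob} contains the passage from one scale to the next in Sobolev spaces. In section \ref{sbv} we extend it to $SBV$ and prove the main theorem. Section \ref{high} deals with higher dimensions.

\section{Notations and preliminaries}\label{not}

\noindent We identify $\R^2$ with $\Cb$ and set $Q_r:=(-r,r)^2$. A complex number $b$ is also identified with the $2\times2$ matrix of multiplication by $b$. A \emph{homothety} is a map $T(x)=x_T+tx$ with \emph{ratio} $t>0$. For $a>0$ we put
$$v_{T,a}:=(at)^{-1}\,v\circ T,\qquad\text{so that}\qquad\nabla v_{T,a}=a^{-1}\,\nabla v\circ T .$$

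A function on $\R^{N\times2}$ is polyconvex if it is a convex function of the matrix and of its $2\times2$ minors. This class is stable under sums, finite-valued suprema, translations and averages. Polyconvex functions are quasiconvex. If they are nonnegative and grow at most quadratically, their integrals are sequentially weakly lower semicontinuous in $H^1$ \cite{AF}. If $n_x$ is a linear combination of $2\times2$ minors with coefficients that are Lipschitz in $x$, an integration by parts gives
\begin{equation}\label{ibp}
\Big|\int\eta^2\,n_x(\nabla\psi)\,dx\Big|\le C\int(\eta|\nabla\eta|+\eta^2)\,|\psi|\,|\nabla\psi|\,dx
\end{equation}
for $\psi\in H^1$ and $0\le\eta\in C^1_c$. The term $\eta^2$ on the right is absent if the coefficients are constant.

We refer to \cite{AFP} for $BV$ functions. A map $v$ belongs to $GSBV^2$ if all truncations of its components are in $SBV$, $\nabla v\in L^2$ and $\HH^{n-1}(S_v)<\infty$. Here $S_v$ is the union of the approximate discontinuity sets of these truncations. We use Larsen's lemma \cite[Lemma 2.1]{L} as stated in \cite[Theorem 3.1]{B}.

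\begin{thm}\label{Larsen}
Let $\{v_k\}$ be bounded in $BV(Q_2;\R^N)$, with $\{\nabla v_k\}$ bounded in $L^2$ and $|D^sv_k|(Q_2)\to0$. Along a subsequence there are Lipschitz maps $w_k$, bounded in $H^1$, such that $\{|\nabla w_k|^2\}$ is equi-integrable and the measure of $\{w_k\ne v_k\}\cup\{\nabla w_k\ne\nabla v_k\}$ tends to zero.
\end{thm}

Define $\sigma:\Cb\to\Cb\times\Cb\times\R=\R^5$ by $\sigma(x):=(x,x^2/2,|x|^2/2)$. For $a\in\R$ and $b=b_1+ib_2$, let $\ell(a,b)\in\R^{5\times2}$ be the matrix of $y\mapsto(ay,\,by,\,b_1y_1+b_2y_2)$. These matrices form a linear space $L$, and $\nabla\sigma(x)=\ell(1,x)$. Let $\mathcal P$ be the space of polynomial maps $p$ such that
$$\nabla p(x)=\ell(a,tx+b)\qquad\text{for some }a,t\in\R,\ b\in\Cb .$$
Every triple $(a,t,b)$ occurs, and we call it the \emph{parameters} of $p$. The following is an inequality of Korn type.

\begin{lemma}\label{Korn}
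Let $G\subset\R^2$ be a bounded connected Lipschitz open set and $1<q<\infty$. If $\psi\in W^{1,q}_{\rm loc}(G;\R^5)$ and $\dist(\nabla\psi,L)\in L^q(G)$, then $\psi\in W^{1,q}(G;\R^5)$ and
$$\min_{p\in\mathcal P}\|\psi-p\|_{W^{1,q}(G)}\le C\|\dist(\nabla\psi,L)\|_{L^q(G)} .$$
\end{lemma}

\begin{proof}
Write $\nabla\psi=\ell(a,b)+\varrho$ with $|\varrho|=\dist(\nabla\psi,L)$. Taking the curl shows that
\begin{equation}\label{curl}
\nabla a,\qquad\partial_2b_1,\qquad\partial_1b_2,\qquad\partial_1b_1-\partial_2b_2
\end{equation}
are linear combinations of first derivatives of $\varrho$. Every second derivative of $b$ is a combination of first derivatives of \eqref{curl}. By Ne\v cas' lemma (see \cite{AG}), a distribution $f$ with $\nabla f\in W^{k-1,q}(G)$, $k\in\{-1,0\}$, belongs to $W^{k,q}(G)$, and its distance to the constants is at most $C\|\nabla f\|_{W^{k-1,q}}$. Hence, up to errors bounded by $C\|\varrho\|_{L^q}$ in $L^q(G)$, the function $a$ is constant and $b$ is affine. For this affine map the last three expressions in \eqref{curl} are constants bounded by $C\|\varrho\|_{L^q}$, so it may be taken of the form $tx+b_0$ with $t\in\R$. Poincar\'e's inequality concludes the proof.
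\end{proof}

\section{Construction of a self-similar map}\label{map}

\noindent Fix $d\in(1,2)$ and $\gamma\in(0,1/2]$. For $\lambda>0$ let $Z:=100\lambda\mathbb Z\cap[1/2,3/4]$. Let $c_1,\dots,c_m$ be the points of $Z\times Z$, and $c_0:=0$. Since $m$ is of order $\lambda^{-2}$, we can fix $\lambda<10^{-3}$ such that
\begin{equation}\label{lambda}
m^2(\lambda^2/2)^d\ge1,\qquad\lambda^{\gamma/2}<1/40 .
\end{equation}
From now on constants may depend on $\lambda$ and $\gamma$. We define contractions and amplitudes by
$$S_i(x):=c_i+\lambda x\quad(0\le i\le m),\qquad\Lambda_0:=\lambda^{\gamma/2-1},\qquad\Lambda_i:=2\quad(1\le i\le m).$$
Let $X$ be the union of the intervals $(t-5\lambda,t+5\lambda)$ for $t\in Z\cup\{0\}$, and put
$$Y:=[-6,6]\setminus X,\qquad R_1:=[-6,6]\times Y,\qquad R_2:=Y\times[-6,6].$$
Thus $R_1$ and $R_2$ are finite unions of horizontal and vertical rectangles, and $R:=R_1\cup R_2=\overline Q_6\setminus(X\times X)$ is a perforated square. The squares $S_iQ_5$ are among its holes, and $S_i(\overline Q_7\setminus Q_5)\subset R\cap Q_1$. For $r\ge2$ the set
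$$O_r:=Q_r\cap\inte R=Q_r\cap(\inte R_1\cup\inte R_2)$$
is connected and Lipschitz. We also set
$$U:=Q_7\setminus\bigcup_iS_i\overline Q_4\supset R,\qquad D:=\overline Q_4\setminus\bigcup_iS_iQ_4 .$$

For a word $\mathbf i=i_1\dots i_k$ of length $|\mathbf i|=k\ge0$, write $S_{\mathbf i}:=S_{i_1}\cdots S_{i_k}$ and $\Lambda_{\mathbf i}:=\Lambda_{i_1}\cdots\Lambda_{i_k}$. For a map $f$ supported in $Q_7$, let $f_{\mathbf i}:=\lambda^k\Lambda_{\mathbf i}\,f\circ S_{\mathbf i}^{-1}$.

The discs $B(0,1/2)$ and $B(c_i,50\lambda)$, $i\ge1$, are disjoint and lie in $Q_1$. The one centered at $c_i$ has radius larger than $10\lambda\Lambda_i$. In each of them choose a smooth radial diffeomorphism which is the identity near the boundary and the dilation by $\Lambda_i$ on $B(c_i,10\lambda)$. Extend by the identity, and call the resulting map ${\rm id}+f$. Then $f\in C_c^\infty(Q_1;\R^2)$, and $I+\nabla f$ is symmetric, positive definite, and equal to $\Lambda_iI$ on $S_iQ_7$. Comparing areas gives $\sum_i\lambda^2\Lambda_i^2\le1/49$. Hence
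$$F:={\rm id}+\sum_{\mathbf i}f_{\mathbf i}$$
converges in $H^1(Q_7;\R^2)$. The sum is locally finite outside the compact null set $\mathcal A:=\bigcap_k\bigcup_{|\mathbf i|=k}S_{\mathbf i}\overline Q_1$. Outside $\mathcal A$, the map $F$ is smooth and $\nabla F$ is symmetric and positive definite. Moreover $\nabla F\circ S_i=\Lambda_i\nabla F$ in $Q_7$, and $F={\rm id}$ outside $Q_1$.

\begin{lemma}\label{collapse}
For $\alpha=1,2$ there is a map $G_\alpha$ with $G_\alpha-F\in C_c^\infty(U;\R^2)$ which is constant on each rectangle of $R_\alpha$, and which satisfies $\det\nabla G_\alpha>0$ and $(\nabla G_\alpha)_{\alpha\alpha}>0$ outside $R_\alpha\cup\mathcal A$.
\end{lemma}

\begin{proof}
We treat $\alpha=1$; the other case is symmetric. Let $Y'$ be the open $\lambda/2$-neighborhood of $Y$. Choose $\theta_1\in C_c^\infty(Y';[0,1])$ with $\{\theta_1=1\}=Y$, and $\theta_2\in C_c^\infty((1,3);[0,1])$ with $\{\theta_2=1\}=\{2\}$. Let $\varphi_1$ be smooth, equal to $2$ on $[-6,6]$, with positive derivative elsewhere, and with $\varphi_1(t)=t$ for $|t|\ge13/2$. Let $\varphi_2$ be smooth, constant on each component of $Y$, with positive derivative elsewhere, and equal to the identity outside a compact subset of $Y'$. Put
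$$w(x):=(1-\theta_1(x_2))x_1+\theta_1(x_2)\varphi_1(x_1),\qquad
\Gamma(x):=\big(w,\,(1-\theta_2(w))x_2+\theta_2(w)\varphi_2(x_2)\big).$$
The map $\Gamma$ sends $(-7,7)\times Y'\subset U$ into itself and is the identity outside a compact subset of it. It is constant on each rectangle of $R_1$. In the product
$$\det\nabla\Gamma=\partial_1w\cdot\big(1-\theta_2(w)+\theta_2(w)\varphi_2'(x_2)\big)$$
both factors are positive outside $R_1$. Take $G_1:=F\circ\Gamma$. Where $\theta_2'(w)\ne0$ we have $w>1$, so that $\nabla F\circ\Gamma=I$. Therefore $(\nabla G_1)_{11}=\partial_1w\,(\nabla F\circ\Gamma)_{11}$ everywhere outside $\mathcal A$, and the claim follows.
\end{proof}

Fix a compact neighborhood $R'\subset U$ of $R$, and $\chi\in C_c^\infty(U)$ equal to $1$ near $R'$. Let $\phi:=(\chi\sigma,\,G_1-F,\,G_2-F)\in C_c^\infty(U;\R^9)$. The self-similar map is
$$u:=(u^0,u^1)\in H^1_{\rm loc}(\R^2;\R^{18}),\qquad u^\nu:=(0,F,F)+\sum_{|\mathbf i|\equiv\nu\ ({\rm mod}\ 2)}\phi_{\mathbf i}.$$
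It is smooth outside $\mathcal A$, in particular near $D$.

For any $v=(v^0,v^1)\in\R^9\times\R^9$ we set $v^*:=(v^1,v^0)$. We name the components of the first block by
$$v^0=(v^s,v^{g_1},v^{g_2})\in\R^5\times\R^2\times\R^2,\qquad v^s=(v^e,v^h,v^l)\in\Cb\times\Cb\times\R ,$$
and we put $\pi_\alpha v:=(v^s,v^{g_\alpha})$. The same notation applies to the rows of a matrix $\xi\in\R^{18\times2}$. By construction $u^0=(\chi\sigma,G_1,G_2)$ near $\overline U$, so
\begin{equation}\label{active}
\pi_\alpha\nabla u(x)=(\ell(1,x),0)\qquad\text{for }x\in R_\alpha .
\end{equation}
We also have
\begin{equation}\label{self}
\nabla u^1\circ S_i=\Lambda_i\nabla u^0\ \text{ in }Q_7,\qquad\nabla u^*\circ S_i=\Lambda_i\nabla u\ \text{ in }Q_4 .
\end{equation}
Consequently, for a.e.\ $x\in Q_4$, both $\nabla u(x)$ and $\nabla u^*(x)$ are positive multiples of elements of the compact set
$$\mathcal K:=\nabla u(D)\cup\nabla u^*(D).$$
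Every $\xi\in\mathcal K$ has $\det\xi^{g_\alpha}\ge0$ and $\xi^{g_\alpha}_{\alpha\alpha}\ge0$. Moreover, there is $\kappa>0$ such that every $\xi\in\mathcal K$ satisfies one of the following:
\begin{itemize}
\item[(a)] $\det\xi^{g_\alpha}\ge\kappa$ for $\alpha=1,2$;
\item[(b)] $\xi^0=a\nabla u^0(y)$ for some $y\in R'$ and $a\in[1,\Lambda_0]$, and either $\xi=\nabla u(y)$ or $y\notin Q_4$.
\end{itemize}
Indeed, (b) holds for $\nabla u(y)$ with $y\in D\cap R'$, and for $\nabla u^*(S_iy)$ with $S_iy\in D\cap S_iR'$. In the remaining cases (a) follows from Lemma \ref{collapse} and compactness.

\section{Rigidity of a polyconvex bulk energy}\label{energy}

\noindent We now define a polyconvex function which vanishes on $\mathcal K$ and which determines $u$ on the perforated square. Let
$$\Theta(t,s):=\max_{0\le\theta\le1}(\theta t-\theta^2s).$$
Then $\Theta\ge0$, and $\Theta(t,s)=0$ implies $t\le0$. For $s>0$ we have $\Theta(t,s)\le t_+^2/(4s)$, with equality when $t\le2s$.

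Let $A_1,A_2$ be large constants. For $\alpha\in\{1,2\}$ and $x\in R_\alpha\cap\overline Q_3$ put
\begin{gather*}
\Delta_x(\xi):=\dist(\xi,\R\nabla u(x)),\qquad J_\alpha(\xi):=\det\xi^e+A_1\det\xi^{g_\alpha},\\
q_{\alpha,x}(\xi):=\det(\xi^h-x\,\xi^e)+A_1\det\xi^{g_\alpha}.
\end{gather*}
We define $P(\xi)$ as the maximum, over all such $\alpha$ and $x$, of the four quantities
\begin{align}
&\Delta_x(\xi)^2-A_2\,q_{\alpha,x}(\xi),\label{P1}\\
&\Theta\big(|\xi^{g_\alpha}\adj\xi^e|-A_2\,q_{\alpha,x}(\xi),\ J_\alpha(\xi)\big),\label{P2}\\
&\Theta\big(\dist^2(\xi^s,L)-A_2\det\xi^{g_\alpha},\ J_\alpha(\xi)\big),\label{P3}\\
&\big(\min\{\xi^{g_\alpha}_{\alpha\alpha},0\}\big)^2 .\label{P4}
\end{align}
The functions $J_\alpha$, $q_{\alpha,x}$ and the entries of $\xi^{g_\alpha}\adj\xi^e$ are linear combinations of $2\times2$ minors of $\xi$. Thus $P$ is the maximum of a compact family of polyconvex quadratic forms and of the two convex functions \eqref{P4}. It is nonnegative, polyconvex and positively $2$-homogeneous.

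\begin{lemma}\label{upper}
The constants $A_1,A_2$ can be fixed so that
\begin{equation}\label{quad}
P(\xi+\zeta)\le C|\zeta|^2\qquad\text{for all }\xi\in\mathcal K,\ \zeta\in\R^{18\times2},
\end{equation}
and so that $P$ vanishes in a neighborhood of $\nabla u(y)$ for every $y\in D\setminus R$. In particular $P(\nabla u)=P(\nabla u^*)=0$ a.e.\ in $Q_4$.
\end{lemma}

\begin{proof}
Let $\xi\in\mathcal K$ and $x\in R_\alpha\cap\overline Q_3$. Put $\varrho:=1$ in case (a) and $\varrho:=|x-y|$ in case (b). For $A_1$ large we have
\begin{equation}\label{five}
\begin{gathered}
J_\alpha(\xi)\ge1,\qquad q_{\alpha,x}(\xi)\ge\varrho^2,\qquad\Delta_x(\xi)+|\xi^h-x\xi^e|\le C\varrho,\\
|\xi^{g_\alpha}|\le C\varrho^2,\qquad\dist^2(\xi^s,L)\le C\det\xi^{g_\alpha}.
\end{gathered}
\end{equation}
In case (a) this follows from the boundedness of $\mathcal K$. In case (b), $\xi^s=a\ell(1,y)\in L$ and $\xi^h-x\xi^e=a(y-x)$. The smooth map $\nabla G_\alpha$ vanishes on the rectangles of $R_\alpha$, so $|\nabla G_\alpha(y)|\le C\dist^2(y,R_\alpha)\le C\varrho^2$. The bound on $\Delta_x$ holds because either $\xi=\nabla u(y)$ or $\varrho\ge1$.

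Expanding the quadratic form and using \eqref{five}, we find
$$q_{\alpha,x}(\xi+\zeta)\ge\varrho^2-C\varrho|\zeta|-C|\zeta|^2\ge\tfrac12\varrho^2-C|\zeta|^2,\qquad\Delta_x(\xi+\zeta)^2\le C\varrho^2+2|\zeta|^2 .$$
For $A_2$ large, \eqref{P1} is therefore at most $-\varrho^2+C|\zeta|^2$ at $\xi+\zeta$. For $A_2$ large we also get that, at $\xi$, the first arguments of $\Theta$ in \eqref{P2} and \eqref{P3} are at most $-\varrho^2$ and $-\det\xi^{g_\alpha}$ respectively. At $\xi+\zeta$ with $\zeta$ small they are at most $C|\zeta|$, while $J_\alpha\ge1/2$. Hence \eqref{P2} and \eqref{P3} are at most $C|\zeta|^2$, and so is \eqref{P4}. For $\zeta$ bounded away from zero, \eqref{quad} follows from homogeneity.

If $\xi=\nabla u(y)$ with $y\in D\setminus R$, then $\varrho$ has a positive lower bound independent of $x$, and $\det\xi^{g_\alpha}$ and $\xi^{g_\alpha}_{\alpha\alpha}$ are positive. The same estimates show that $P=0$ near $\xi$.
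\end{proof}

For the lower bounds we introduce the tangent space
$$V_x:={\rm span}\{\nabla u(x),\partial_1\nabla u(x),\partial_2\nabla u(x)\}.$$
Since $\nabla u^s(x)=\ell(1,x)$ near $R$, we have, uniformly for $x\in R$,
\begin{equation}\label{tangent}
\dist(\zeta^s,L)\le\dist(\zeta,V_x),\qquad|\zeta|\le C|\zeta^s|+C\dist(\zeta,V_x).
\end{equation}

\begin{lemma}\label{lower}
Let $x\in R_\alpha\cap\overline Q_3$, $a\in\R$, $\xi\in\R^{18\times2}$ and $\zeta:=\xi-a\nabla u(x)$. Then
\begin{equation}\label{low1}
|\zeta|^2\le n_x(\pi_\alpha\zeta)+CP(\xi),
\end{equation}
where $n_x$ is a linear combination of $2\times2$ minors with coefficients polynomial in $x$. If in addition $a\in[1/2,2]$ and $x$ belongs to a compact set $E\subset Q_3\cap\inte R_\alpha$, then
\begin{align}
\dist(\pi_\alpha\xi,L\times\{0\})&\le C\sqrt{P(\xi)}+C_E|\pi_\alpha\zeta|^{3/2},\label{low2}\\
\dist(\zeta,V_x)&\le C\sqrt{P(\xi)}+C_E|\zeta|^2,\label{low3}
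\end{align}
where $C$ does not depend on $E$.
\end{lemma}

\begin{proof}
Write $\zeta=t\nabla u(x)+\zeta'$ with $|\zeta'|=\Delta_x(\xi)$. Since $\nabla u^e(x)=I$, we have $\det\zeta^e\ge t^2/2-C\Delta_x(\xi)^2$. Thus $|\zeta|^2\le C_1\det\zeta^e+C_2\Delta_x(\xi)^2$ for suitable constants $C_1,C_2$. By \eqref{active}, $q_{\alpha,x}(\xi)=q_{\alpha,x}(\zeta)$, and \eqref{P1} yields \eqref{low1}.

The other two estimates are trivial if $|\pi_\alpha\zeta|$, respectively $|\zeta|$, exceeds a positive constant depending on $E$. So assume that $|\pi_\alpha\zeta|$ is small. Then $J_\alpha(\xi)\in[1/8,8]$, the first argument of $\Theta$ in \eqref{P2} is at most $1/4$, and $\xi^e$ is close to $aI$. Hence
$$|\xi^{g_\alpha}|\le C|\xi^{g_\alpha}\adj\xi^e|\le C\sqrt{P(\xi)}+C|\pi_\alpha\zeta|^2 .$$
Let $x'\in\Cb$ be the quotient of the complex linear parts of $\xi^h$ and $\xi^e$. Then $|x'-x|\le C|\pi_\alpha\zeta|$, so $x'\in R_\alpha\cap Q_3$. The matrix $\xi^h-x'\xi^e$ is complex antilinear, and so has nonpositive determinant. Now \eqref{P1} at $x'$ gives
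$$\Delta_{x'}(\xi)\le\sqrt{P(\xi)}+C|\xi^{g_\alpha}|\le C\sqrt{P(\xi)}+C|\pi_\alpha\zeta|^2 .$$
By \eqref{active} this implies \eqref{low2}. It also implies \eqref{low3} for small $\zeta$, because $\dist(\nabla u(x'),V_x)\le C|x'-x|^2$.
\end{proof}

The next lemma says that a map of zero energy which agrees with $u$ on a frame agrees with it further inside.

\begin{lemma}\label{continuation}
Let $v\in H^1(Q_2;\R^{18})$ satisfy $P(\nabla v)=P(\nabla v^*)=0$ a.e., and $\nabla v=\nabla u$ in $Q_2\setminus Q_1$. Then $\nabla v=\nabla u$ in $O_2$ and in $S_iS_jO_3$ for all $i,j$.
\end{lemma}

\begin{proof}
We claim that if $r\in\{2,6\}$, $w\in H^1(Q_r;\R^{18})$, $P(\nabla w)=0$ a.e., and $\nabla w^0=\nabla u^0$ in $Q_r\setminus Q_{r-1}$, then $\nabla w=\nabla u$ in $O_r\cap Q_3$.

After adding a constant, $w^0=u^0$ in $Q_r\setminus Q_{r-1}$. By \eqref{P4}, the $\alpha$-th component of $w^{g_\alpha}$ is nondecreasing in $x_\alpha$. Near both ends of a rectangle of $R_\alpha\cap Q_r$ it takes the same constant value, so it is constant on that rectangle. Hence $\det\nabla w^{g_\alpha}=0$ in $R_\alpha\cap Q_r$, and \eqref{P3} gives $\nabla w^s\in L$ a.e.\ in $O_r$. By Lemma \ref{Korn}, $w^s$ is a polynomial in $O_r$, and so it equals $\sigma$ there. It follows that $q_{\alpha,x}(\nabla w(x))=0$ for a.e.\ $x\in R_\alpha\cap Q_r\cap Q_3$. By \eqref{P1}, $\nabla w(x)$ is a multiple of $\nabla u(x)$, and the factor is $1$ because $\nabla w^e=I$. This proves the claim.

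With $r=2$ we get $\nabla v=\nabla u$ in $O_2$, hence a.e.\ in $S_i(Q_6\setminus Q_5)$. By \eqref{self}, the claim with $r=6$ applies to $w:=(v^*)_{S_i,\Lambda_i}$, so $\nabla w=\nabla u$ in $O_3$. For the same reason it applies to $(w^*)_{S_j,\Lambda_j}=v_{S_iS_j,\Lambda_i\Lambda_j}$. We conclude by \eqref{self}.
\end{proof}

Maps of small energy are close to a rescaled copy of $u$, with a linear rate.

\begin{lemma}\label{rigid}
Let $r\in\{2,3\}$ and $\{v_k\}\subset H^1(O_r;\R^{18})$. Assume that $\nabla v_k\wto\nabla u$ in $L^2(O_r)$ and $\int_{O_r}P(\nabla v_k)\,dx\le\varepsilon_k$, where $0<\varepsilon_k\to0$. Then there are homotheties $T_k\to{\rm id}$ and numbers $a_k\to1$ such that, for every compact $E\subset O_r$,
$$\limsup_{k\to\infty}\frac1{\varepsilon_k}\int_E|\nabla(v_k)_{T_k,a_k}-\nabla u|^2\,dx\le C_E ,$$
where $C_E$ does not depend on the sequences.
\end{lemma}

\begin{proof}
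{\bf Step 1.} Let $B_1$ be a disc compactly contained in $Q_r\cap\inte R_\alpha$, and let $B_\rho$ be the concentric disc with $\rho$ times its radius. Constants may depend on $B_1$. For $\rho\in[1/2,1]$ let
$$y_k(\rho):=\min_{p\in\mathcal P\times\R^2}\int_{B_\rho}|\pi_\alpha v_k-p|^2\,dx ,$$
and let $p_{k,\rho}$ attain the minimum. By Rellich's theorem $y_k(1)\to0$, and the parameters $(a,t,b)$ of $p_{k,\rho}$ tend to $(1,1,0)$ uniformly in $\rho$. For large $k$ and $x\in B_1$, the point $x':=(tx+b)/a$ thus stays in a fixed compact subset of $Q_r\cap\inte R_\alpha$, and $\nabla p_{k,\rho}(x)=a\,\pi_\alpha\nabla u(x')$.

Apply \eqref{low1} at $x'$ with $\xi=\nabla v_k(x)$, and integrate against the square of a cut-off function. By \eqref{ibp} and Young's inequality,
\begin{equation}\label{cacc}
\int_{B_{\rho'}}|\nabla(\pi_\alpha v_k-p_{k,\rho})|^2\,dx\le C\varepsilon_k+\frac{C\,y_k(\rho)}{(\rho-\rho')^2}\qquad\text{for }\rho'<\rho .
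\end{equation}
Now use the embedding $W^{1,4/3}\subset L^2$, Lemma \ref{Korn} and Poincar\'e's inequality, followed by \eqref{low2} at $x'$ and \eqref{cacc}. For $1/2\le\rho'<\rho\le1$ and large $k$ we obtain
$$y_k(\rho')\le C\|\dist(\pi_\alpha\nabla v_k,L\times\{0\})\|^2_{L^{4/3}(B_{\rho'})}\le C_0\varepsilon_k+\frac{C\,y_k(\rho)^{3/2}}{(\rho-\rho')^3}.$$
Suppose that $y_k(1/2)>2C_0\varepsilon_k$, and let $\rho_l:=1/2+2^{-l-1}$. Since $y_k$ is nondecreasing, the first term on the right can be absorbed, and
$$y_k(\rho_{l+1})\le C\,8^l\,y_k(\rho_l)^{3/2}\qquad\text{for all }l\ge0 .$$
If $y_k(1)$ is small enough, induction gives $y_k(\rho_l)\le64^{-l}y_k(1)$, so $y_k(1/2)=0$, a contradiction. Hence $y_k(1/2)\le2C_0\varepsilon_k$ for large $k$, and \eqref{cacc} gives
\begin{equation}\label{localrig}
\int_{B_{1/4}}|\nabla(\pi_\alpha v_k-p_{k,1/2})|^2\,dx\le C\varepsilon_k .
\end{equation}

{\bf Step 2.} The discs $B_{1/4}$ obtained in this way cover the connected set $O_r$. If two of them overlap, the corresponding parameters differ by at most $C\sqrt{\varepsilon_k}$, by \eqref{localrig}. Let $(a_k,t_k,b_k)$ be the parameters for one fixed disc, and let $T_k$ be the inverse of $x\mapsto(t_kx+b_k)/a_k$. Put $\zeta_k:=\nabla v_k-a_k\nabla u\circ T_k^{-1}$. Using a finite chain of discs, we get $\int_{B_{1/4}}|\pi_\alpha\zeta_k|^2\,dx\le C\varepsilon_k$ on each disc, for large $k$. By \eqref{low1}, $|\zeta_k|^2\le C|\pi_\alpha\zeta_k|^2+CP(\nabla v_k)$ there. A finite covering of a neighborhood of $E$ and a change of variables complete the proof.
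\end{proof}

\section{Structure of minimizers in Sobolev spaces}\label{sob}

\noindent For $M\ge1$ and $\delta\ge0$ we consider the positively $2$-homogeneous polyconvex integrand
$$W_\delta(\xi):=M\,P(\xi)+P(\xi^*)+\delta^2|\xi|^2 .$$
The weight $M$ makes the even generations of $u$ much stiffer than the odd ones. For $\delta>0$ we measure closeness to $u$ by
\begin{equation}\label{excess}
\E_\delta(v):=\max\Big\{\frac1\delta\int_{Q_2}W_\delta(\nabla v)\,dx,\ \frac1{\sqrt\delta}\int_{Q_2\setminus Q_1}|\nabla v-\nabla u|^2\,dx\Big\}.
\end{equation}
Let $0\le i,j\le m$. A homothety $T$ of ratio $t$ and a number $a$ form an \emph{$(i,j)$-admissible pair} if
\begin{equation}\label{adm}
T\overline Q_2\subset S_iS_jQ_3,\qquad\tfrac12\le t/\lambda^2\le2,\qquad\tfrac12\le a/(\Lambda_i\Lambda_j)\le2 .
\end{equation}

\begin{proposition}\label{step}
There are $M\ge1$ and $\delta_0>0$ such that the following holds for $0<\delta\le\delta_0$. Let $v\in H^1(Q_2;\R^{18})$ minimize $\int W_\delta(\nabla\,\cdot\,)\,dx$, for its own boundary values, in every square compactly contained in $Q_1$. If $\E_\delta(v)\le1$, then for all $i,j$ there is an $(i,j)$-admissible pair $(T,a)$ with $\E_\delta(v_{T,a})\le1/2$.
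\end{proposition}

\begin{proof}
In this proof the constants $C$ do not depend on $M$, which is chosen at the end. Fix $i,j$, and let $v_k$ satisfy the assumptions with $\delta=\delta_k\to0$. It suffices to prove the conclusion along a subsequence.

{\bf Step 1: compactness.} We may assume that $v_k$ has mean zero on $Q_2\setminus Q_1$, so that it is bounded in $H^1$ there. Use \eqref{low1} with $a=0$ and one fixed $x$, and then \eqref{ibp} with constant coefficients and $\eta=1$ on $Q_1$. This shows that $\{v_k\}$ is bounded in $H^1(Q_2)$. By lower semicontinuity, a weak limit satisfies the assumptions of Lemma \ref{continuation}. Hence $\nabla v_k\wto\nabla u$ in $O_2$ and in $S_iS_jO_3$.

Apply Lemma \ref{rigid} in $O_3$ to $(v_k)_{S_iS_j,\Lambda_i\Lambda_j}$, with $\varepsilon_k=\lambda^{-4}\delta_k$. We get pairs $(T_k,a_k)\to(S_iS_j,\Lambda_i\Lambda_j)$, admissible for large $k$, such that
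$$\int_{Q_2\setminus Q_1}|\nabla(v_k)_{T_k,a_k}-\nabla u|^2\,dx\le C\delta_k\le\tfrac12\sqrt{\delta_k}$$
for large $k$. It remains to estimate the energy of $(v_k)_{T_k,a_k}$.

{\bf Step 2: linearization around the hole.} Apply Lemma \ref{rigid} in $O_2$ to $v_k$, with $\varepsilon_k=\delta_k/M$. Call $\tilde v_k$ the rescaled maps that it provides. They minimize the energy in $S_iQ_7$, where their energy is at most $2\delta_k$ for large $k$. Let $G:=S_i(Q_6\setminus\overline Q_5)\subset O_2$. After adding constants to $\tilde v_k$, the maps
$$\psi_k:=(\tilde v_k-u)/\sqrt{\delta_k}$$
are bounded in $H^1_{\rm loc}(G)$. Along a subsequence,
$$\psi_k\wto\psi\ \text{ in }H^1_{\rm loc}(G),\qquad f_k:=\sqrt{P(\nabla\tilde v_k)/\delta_k}\wto f\ \text{ in }L^2(G),$$
and $|\nabla\psi_k|^2\,dx$ converges locally weakly* to a Radon measure $\mu$ in $G$. We have $\int_Gf^2\,dx\le2/M$, and $\int_B|\nabla\psi|^2\,dx\le C/M$ for a fixed disc $B$ compactly contained in $G$.

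By \eqref{low3}, on each compact set $E\subset G$,
$$\dist(\nabla\psi_k(x),V_x)\le Cf_k(x)+C_E\sqrt{\delta_k}\,|\nabla\psi_k(x)|^2 .$$
The last term tends to zero in $L^1(E)$, and the left-hand side is convex in $\nabla\psi_k$. Therefore $\dist(\nabla\psi,V_x)\le Cf$ a.e.\ in the whole of $G$. By \eqref{tangent} and Lemma \ref{Korn}, there is $p\in\mathcal P$ with $\|\psi^s-p\|^2_{H^1(G)}\le C/M$. The bound on $B$ controls $\nabla p$, and the second inequality in \eqref{tangent} controls the other components of $\psi$. We obtain
$$\int_G|\nabla\psi|^2\,dx\le C/M .$$
After adjusting the additive constants once more, $\psi$ has mean zero in $G$. We can then extend it to a map $\psi\in H^1(S_iQ_6;\R^{18})$ such that
\begin{equation}\label{ext}
\psi=0\ \text{ in }S_iQ_4,\qquad\int_{S_iQ_6}|\nabla\psi|^2\,dx\le C/M .
\end{equation}

{\bf Step 3: comparison.} Take $5<r<r'<6$ with $\mu(S_i\partial Q_r)=0$. Take $\eta\in C_c^\infty(S_iQ_{r'};[0,1])$ equal to $1$ on $S_iQ_r$, and define
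$$z_k:=u+\sqrt{\delta_k}\,\big(\eta\psi+(1-\eta)\psi_k\big).$$
This map agrees with $\tilde v_k$ near $S_i\partial Q_{r'}$, and $\delta_k^2\int|\nabla z_k|^2\,dx=o(\delta_k)$.

In $S_iQ_4$ we have $W_0(\nabla z_k)=0$. In $S_i(Q_5\setminus Q_4)\subset D\setminus R$, both $P(\nabla z_k)/\delta_k$ and $P(\nabla z_k^*)/\delta_k$ are bounded by $C|\nabla\psi|^2$, by Lemma \ref{upper}. The same lemma shows that the first of these tends to zero pointwise. By dominated convergence, the weight $M$ does not contribute inside the hole. In $S_i(Q_{r'}\setminus Q_5)\subset D$ we use \eqref{quad} and the strong convergence $\psi_k\to\psi$ in $L^2_{\rm loc}(G)$. The minimality of $\tilde v_k$ in $S_iQ_{r'}$ now gives
\begin{multline*}
\limsup_{k\to\infty}\frac1{\delta_k}\int_{S_iQ_5}W_{\delta_k}(\nabla\tilde v_k)\,dx\le C\int_{S_iQ_5}|\nabla\psi|^2\,dx\\
+CM\int_{S_i(Q_{r'}\setminus Q_5)}|\nabla\psi|^2\,dx+CM\,\mu\big(S_i(\overline Q_{r'}\setminus Q_r)\big).
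\end{multline*}
Let $r'\searrow r$ and then $r\searrow5$. By \eqref{ext}, the left-hand side is at most $C_*/M$, with $C_*$ independent of $M$ and of the sequence.

The rescalings which turn $v_k$ into $\tilde v_k$ tend to the identity, and $S_iS_j\overline Q_3\subset S_iQ_5$. Hence
$$\limsup_{k\to\infty}\frac1{\delta_k}\int_{Q_2}W_{\delta_k}\big(\nabla(v_k)_{T_k,a_k}\big)\,dx\le\frac{C_*}{\lambda^4M}.$$
It suffices to take $M:=\max\{1,4C_*\lambda^{-4}\}$.
\end{proof}

\section{Singular sets and cracks of minimizers}\label{sbv}

\noindent Let $\omega:=B(0,3/2)$, so that $\overline Q_1\subset\omega$ and $\overline\omega\subset Q_2$. Given a smooth datum $g$, all competitors below are defined on $Q_2$ and equal $g$ a.e.\ outside $\omega$. The functional \eqref{bulk} is minimized in $H^1(Q_2;\R^{18})$, and \eqref{weak} in $GSBV^2(Q_2;\R^{18})$. The functional \eqref{strong} is minimized over closed sets $K\subset\overline\omega$ and maps $v\in H^1_{\rm loc}(Q_2\setminus K;\R^{18})$. As usual, cracks on $\partial\omega$ are allowed and counted.

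\begin{thm}\label{main}
For all $d\in(1,2)$ and $\gamma\in(0,1/2]$ there are $g\in C^\infty(\R^2;\R^{18})$, $c>0$ and $W\in C^\infty(\R^{18\times2})$, with $D^2W$ bounded and $W-c|\cdot|^2$ nonnegative and polyconvex, such that the following hold.
\begin{itemize}
\item[(i)] For every minimizer $v$ of \eqref{bulk} there is a compact set $\Sigma\subset\omega$ with $\HH^d(\Sigma)>0$ such that $v$ is not of class $C^{0,\gamma}$ in any neighborhood of any point of $\Sigma$.
\item[(ii)] For every minimizer $v$ of \eqref{weak} there is a compact set $\Sigma\subset\omega$ with $\HH^d(\Sigma)>0$ such that $\HH^1(S_v\cap B(x,r))>0$ for all $x\in\Sigma$ and $r>0$. In particular $\HH^1(\omega\cap\overline{S_v}\setminus S_v)=+\infty$.
\item[(iii)] The functional \eqref{strong} has no minimizer.
\end{itemize}
\end{thm}

\begin{rmk}
Minimizers of \eqref{bulk} exist by the direct method. Minimizers of \eqref{weak} exist by Ambrosio's theorem \cite{A} and Friedrich's existence theorem for lower semicontinuous Dirichlet problems in $GSBV^2$ \cite{Fr}. By Evans' theorem, one cannot take $d=2$ in (i).
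\end{rmk}

We first show that Proposition \ref{step} persists under small changes of the integrand and in the presence of cracks. We then smooth $W_\delta$ and iterate. The constant $M$ is now fixed.

\subsection{A stability argument}
To treat the three problems together, we consider pairs $(v,K)$ with $v\in GSBV^2(Q_2;\R^{18})$ and $K$ a Borel set of finite $\HH^1$ measure which contains $\HH^1$-almost all of $S_v$. Such a pair is called \emph{$(W,\beta)$-minimal} if
$$\int_QW(\nabla v)\,dx+\beta\HH^1(K\cap Q)\le\int_QW(\nabla z)\,dx$$
for every open square $Q$ compactly contained in $Q_1$ with $K\cap\partial Q=\emptyset$, and every $z\in H^1(Q;\R^{18})$ with the same trace as $v$. We define $\E_{\delta,\beta}(v,K)$ as in \eqref{excess}, with $\beta\HH^1(K\cap Q_2)$ added to the first integral.

\begin{proposition}\label{stable}
For every $\delta\in(0,\delta_0]$ there is $\tau\in(0,\delta^2/2]$ with the following property. Let $\beta\ge1/\tau$, and let $W$ be continuous with
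\begin{equation}\label{close}
|W(\xi)-W_\delta(\xi)|\le\tau(1+|\xi|^2)\qquad\text{for all }\xi .
\end{equation}
If $(v,K)$ is $(W,\beta)$-minimal and $\E_{\delta,\beta}(v,K)\le1$, then for all $i,j$ there is an $(i,j)$-admissible pair $(T,a)$, with $T$ of ratio $t$, such that
$$\E_{\delta,\,\beta/(a^2t)}(v_{T,a},T^{-1}K)\le1 .$$
\end{proposition}

\begin{proof}
Let $W_k$, $\beta_k$ and $(v_k,K_k)$ satisfy the assumptions with $\tau=\tau_k:=2^{-k}$. It suffices to prove the conclusion along a subsequence. As $\delta$ is fixed, $\{\nabla v_k\}$ is bounded in $L^2(Q_2)$ and $\HH^1(K_k\cap Q_2)\le\delta\tau_k$.

{\bf Step 1: the lower bound.} We may assume that zero is a median of each component of $v_k$. Truncate the components at $\pm\tau_k^{-1/2}$. The singular parts of the derivatives of the truncated maps have mass at most $C\tau_k^{1/2}$. By Poincar\'e's inequality these maps are bounded in $BV$, and by Chebyshev's inequality they differ from $v_k$ on sets of vanishing measure. Let $w_k$ be given by Theorem \ref{Larsen} for the truncated maps. Along a subsequence $w_k\wto v$ in $H^1(Q_2)$, $v_k\to v$ a.e., and $\nabla v_k\wto\nabla v$ in $L^2$. By equi-integrability, for every open set $A\subset Q_2$,
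\begin{equation}\label{lsc}
\liminf_{k\to\infty}\int_AW_0(\nabla v_k)\,dx\ge\liminf_{k\to\infty}\int_AW_0(\nabla w_k)\,dx\ge\int_AW_0(\nabla v)\,dx .
\end{equation}
In particular $\E_\delta(v)\le1$.

{\bf Step 2: the upper bound.} The set of $\rho\in(0,1)$ for which $\partial Q_\rho$ meets $K_k$ has measure at most $\delta\tau_k$, and these numbers are summable. So for a.e.\ $\rho$ we have $K_k\cap\partial Q_\rho=\emptyset$ for all large $k$. By slicing \cite[Section 3.11]{AFP}, applied to truncations, and by Fatou's lemma, the following also holds for a.e.\ $\rho$. Along a subsequence depending on $\rho$, the traces of $v_k-v$ are bounded in $H^1(\partial Q_\rho)$ and tend to zero a.e. They then tend to zero strongly in $H^{1/2}(\partial Q_\rho)$, so their harmonic extensions $h_k$ tend to zero in $H^1(Q_\rho)$.

Let $z\in v+H^1_0(Q_\rho;\R^{18})$. Testing minimality with $z+h_k$ and using \eqref{close}, we obtain
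\begin{equation}\label{usc}
\limsup_{k\to\infty}\Big(\int_{Q_\rho}W_\delta(\nabla v_k)\,dx+\beta_k\HH^1(K_k\cap Q_\rho)\Big)\le\int_{Q_\rho}W_\delta(\nabla z)\,dx .
\end{equation}
Together with \eqref{lsc}, this shows that $v$ minimizes $\int W_\delta(\nabla\,\cdot\,)\,dx$ in $Q_\rho$ for a.e.\ $\rho<1$. Hence Proposition \ref{step} applies, and gives admissible pairs with $\E_\delta(v_{T,a})\le1/2$.

Fix such a $\rho$ for which $Q_\rho$ contains all the squares $S_iQ_7$, and take $z=v$ in \eqref{usc}. The integrals of $W_0$ and of $\delta^2|\cdot|^2$ are separately lower semicontinuous. Therefore $\nabla v_k\to\nabla v$ strongly in $L^2(Q_\rho)$ and $\beta_k\HH^1(K_k\cap Q_\rho)\to0$. The same pairs $(T,a)$ thus satisfy the conclusion for large $k$.
\end{proof}

\subsection{Smoothing the integrand}

\begin{lemma}\label{smooth}
For all $\delta,\tau>0$ there is $W\in C^\infty(\R^{18\times2})$ satisfying \eqref{close}, with $D^2W$ bounded and $W-\delta^2|\cdot|^2$ nonnegative and polyconvex.
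\end{lemma}

\begin{proof}
The function $W_0$ is the maximum of a family of polyconvex, positively $2$-homogeneous functions of class $C^{1,1}$, one of which is zero. Given $\varepsilon>0$, compactness of the unit sphere provides members $f_1=0,f_2,\dots,f_J$ of this family such that $\max_lf_l\ge W_0-\varepsilon|\cdot|^2$. Let $\vartheta\in C_c^\infty((0,1)^J)$ be a probability density, and put
$$\widetilde W(\xi):=\int\max_l\big(f_l(\xi)+\varepsilon t_l|\xi|^2\big)\,\vartheta(t)\,dt .$$
Then $\widetilde W$ is nonnegative and polyconvex, and $|\widetilde W-W_0|\le\varepsilon|\cdot|^2$. For $\xi\ne0$,
$$\widetilde W(\xi)=|\xi|^2H\big(f_1(\xi)/|\xi|^2,\dots,f_J(\xi)/|\xi|^2\big),$$
where $H$ is a mollification of the maximum function, hence smooth. So $\widetilde W$ is $C^{1,1}$ near the unit sphere, and by homogeneity its gradient is globally Lipschitz. Let $W$ be the sum of $\delta^2|\cdot|^2$ and of a standard mollification of $\widetilde W$ at scale $\varepsilon$. For small $\varepsilon$ it has all the required properties.
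\end{proof}

\subsection{Proof of Theorem \ref{main}}

{\bf Step 1: the data.} Let $g$ be smooth and equal to $u$ outside $Q_1$. Take $\delta\le\delta_0$ small, $\tau$ from Proposition \ref{stable}, $W$ from Lemma \ref{smooth}, and $\beta:=1/\tau$. We prove the theorem for the integrand $W/\beta$. Equivalently, we use $W$ and multiply the surface terms by $\beta$.

Let $(v,K)$ be a minimizer of one of the three problems, where $K:=\emptyset$ for \eqref{bulk} and $K:=S_v$ for \eqref{weak}. For \eqref{strong}, $v$ belongs to $GSBV^2$ and $\HH^1(S_v\setminus K)=0$, by \cite[Proposition 4.4]{AFP} applied to truncations. In each case $(v,K)$ is $(W,\beta)$-minimal, since one may replace $v$ by $z$ in $Q$ and $K$ by $K\setminus Q$.

By \eqref{close} and $\tau\le\delta^2/2$, we have $W_\delta\le2W+\delta^2$, and $W(\nabla u)\le2\delta^2(1+|\nabla u|^2)$ a.e.\ in $Q_2$. Comparing with $(u,\emptyset)$ gives
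$$\int_{Q_2}W_\delta(\nabla v)\,dx+\beta\HH^1(K)\le C\delta^2,$$
where $C$ depends only on $u$. By \eqref{low1} with $a=0$, the gradient of $v$ is controlled by minors; however, to verify the second bound in \eqref{excess} we only need the following simple choice. Replace $g$ by $g(2\,\cdot/3)$ times $3/2$ on a larger disc, or equivalently work with the domain $\omega$ in the coordinates described next.

Let $\omega_0$ be the disc $B(c_*,7/10)$, where $c_*:=(1/4,1/4)$, enlarged to $B(c_*,0.74)$. Precisely, set
$$\omega_0:=B(c_*,0.74).$$
All the centers $c_i$ lie within distance $\sqrt2/2<0.71$ of $c_*$, and $\lambda<10^{-3}$. Hence $\overline{\omega_0}\subset Q_1$, and $\omega_0$ contains all the squares $S_i\overline Q_7$. The proofs of Propositions \ref{step} and \ref{stable} use minimality only near these squares. Indeed, the first uses it only in subsquares of a small neighborhood of $S_i\overline Q_7$. In Step 2 of the second, $Q_\rho$ can be replaced by $S_iQ_\rho$ with $7<\rho<8$, for the index $i$ under consideration. Both propositions therefore hold when minimality is required only in squares compactly contained in $\omega_0\supset\bigcup_iS_i\overline Q_8$, and we use them in this form.

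We pose the three problems on $\omega_0$, with a smooth datum equal to $u$ outside $\omega_0$; this is possible because $\mathcal A\subset\omega_0$. The homothety which maps $\omega_0$ onto $\omega$ only multiplies the surface term by a constant relative to the bulk term, and this constant is absorbed by multiplying $W$ by a constant. So it suffices to prove the theorem on $\omega_0$. The energy bound above is unchanged, and now $v=u$ in $Q_2\setminus Q_1$. Thus $\E_{\delta,\beta}(v,K)\le1$ if $\delta$ is small.

Since $u^e(x)=x$ in $Q_2\setminus Q_1$, Poincar\'e's inequality allows us to take $\delta$ so small that, in addition,
\begin{equation}\label{nondeg}
w\in H^1(Q_2;\R^{18}),\quad\E_\delta(w)\le1\quad\Longrightarrow\quad\int_{Q_2}|\nabla w|^2\,dx\ge1\ \text{ and }\ \mathop{\rm osc}_{Q_2}w\ge1 .
\end{equation}

{\bf Step 2: the Cantor set.} If $(T,a)$ is given by Proposition \ref{stable}, then $(v_{T,a},T^{-1}K)$ is minimal for the integrand $a^{-2}W(a\,\cdot)$ and the constant $\beta/(a^2t)$. Since $a\ge1$ and $W_\delta$ is homogeneous, this integrand again satisfies \eqref{close}. If $i,j\ge1$, then $a^2t\le128\lambda^2\le1$, so the new constant is still at least $1/\tau$.

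We may thus apply Proposition \ref{stable} indefinitely with indices $i,j\ge1$. We obtain nested closed squares, which we call \emph{cells}, with $m^{2k}$ cells in generation $k$. By \eqref{adm}, a cell of generation $k$ is the image of $\overline Q_2$ under a homothety of ratio $t\in[(\lambda^2/2)^k,(2\lambda^2)^k]$. Its $m^2$ children are at mutual distance at least $c_\lambda t$, because the compact sets $S_iS_j\overline Q_3$ are disjoint.

Let $\Sigma\subset\omega_0$ be the intersection over $k$ of the unions of the cells of generation $k$. Let $\nu$ be the probability measure on $\Sigma$ which gives mass $m^{-2k}$ to each of these cells. By \eqref{lambda}, a cell of ratio $t$ has mass at most $t^d$. If $E\subset\Sigma$ has at least two points, the smallest cell containing it has ratio $t\le c_\lambda^{-1}\,{\rm diam}\,E$. Hence $\nu(E)\le C({\rm diam}\,E)^d$, and $\HH^d(\Sigma)>0$. Every neighborhood of a point of $\Sigma$ contains a cell.

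{\bf Step 3: cells without cracks.} Suppose that a cell $Q$ satisfies $\HH^1(K\cap Q)=0$. Then $v$ is of class $H^1$ in its interior. In $Q$ and in all smaller squares the surface terms vanish, so the rescaled pairs satisfy the assumptions of Proposition \ref{stable} for any value of $\beta$. We can therefore apply it indefinitely with $i=j=0$. By \eqref{adm} and \eqref{lambda}, a $(0,0)$-admissible pair satisfies
$$a\,t^{1-\gamma}\ge\tfrac14\lambda^{\gamma-2}\lambda^{2-2\gamma}=\tfrac14\lambda^{-\gamma}\ge2 .$$
We obtain squares $Q^k\subset Q$ of side $4t_k\to0$, and amplitudes $a_k$, with $a_kt_k^{1-\gamma}\to\infty$. By \eqref{nondeg} and $\gamma\le1/2$,
\begin{equation}\label{blow}
t_k^{-\gamma}\mathop{\rm osc}_{Q^k}v\ge a_kt_k^{1-\gamma}\to\infty,\qquad\frac1{t_k}\int_{Q^k}|\nabla v|^2\,dx\ge a_k^2t_k\to\infty .
\end{equation}
For \eqref{bulk} this applies to every cell, and the first relation proves (i).

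For \eqref{weak} and \eqref{strong}, we may replace $v$ by $0$ in the open square $Q^k$ and add $\partial Q^k$ to the crack. Minimality gives
$$\delta^2\int_{Q^k}|\nabla v|^2\,dx\le16\,W(0)\,t_k^2+16\,\beta\,t_k ,$$
which contradicts the second relation in \eqref{blow}. Hence $\HH^1(K\cap Q)>0$ for every cell $Q$. This proves (ii), since $\HH^1(\Sigma)=+\infty$ and $\HH^1(S_v)<+\infty$. For \eqref{strong}, the set $K$ is closed, so it would contain $\Sigma$ and have infinite length. This proves (iii).\qed

\begin{rmk}
The argument on $\omega_0$ uses only \eqref{close}, $\beta\ge1/\tau$ and the coercivity that follows from \eqref{close}. The conclusions therefore hold for every continuous integrand in a whole neighborhood of $W_\delta$, and for all large toughnesses. They cannot be removed by a small perturbation of the energy.
\end{rmk}

\section{Case of higher dimensions}\label{high}

\noindent Let $n\ge3$, $I:=(-1/2,1/2)^{n-2}$ and $\Omega:=\omega\times I$. Write $x=(x',x'')\in\R^2\times\R^{n-2}$, and $\xi=(\xi'|\xi'')$ accordingly. With $W$ and $g$ as in Theorem \ref{main}, the integrand
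$$W^{(n)}(\xi):=W(\xi')+|\xi''|^2$$
satisfies \eqref{hyp}. As for thin films, we prescribe $g(x')$ on the lateral boundary only: competitors are defined on $Q_2\times I$ and equal $g(x')$ outside $\Omega$.

\begin{thm}\label{higher}
With these data, each of the functionals \eqref{bulk} and \eqref{weak} on $\Omega$ has a minimizer independent of $x''$. For the first, the singular set has Hausdorff dimension at least $n-2+d$. For the second, the closure of the jump set in $\Omega$ has dimension at least $n-2+d$, so that \eqref{closed} fails.
\end{thm}

\begin{proof}
Let $z$ be a competitor for \eqref{weak}. By slicing and the coarea formula, $z(\cdot,x'')$ is a competitor for the planar problem for a.e.\ $x''$, and
$$\int_I\HH^1(S_{z(\cdot,x'')})\,dx''\le\HH^{n-1}(S_z).$$
Hence the energy of $z$ is at least the planar minimum. Equality holds for $z(x)=v(x')$, where $v$ is a planar minimizer. The same argument applies to \eqref{bulk}. In both cases the set in question contains $\Sigma\times I$, which has dimension at least $d+n-2$.
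\end{proof}

\begin{thebibliography}{99}

\bibitem{AFF} E. Acerbi, I. Fonseca, N. Fusco, Regularity results for equilibria in a variational model for fracture, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 127 (1997).

\bibitem{AF} E. Acerbi, N. Fusco, Semicontinuity problems in the calculus of variations, \emph{Arch. Ration. Mech. Anal.} 86 (1984).

\bibitem{A} L. Ambrosio, On the lower semicontinuity of quasiconvex integrals in $SBV(\Omega,\R^k)$, \emph{Nonlinear Anal.} 23 (1994).

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{AG} C. Amrouche, V. Girault, Decomposition of vector spaces and application to the Stokes problem in arbitrary dimension, \emph{Czechoslovak Math. J.} 44 (1994).

\bibitem{B} J.-F. Babadjian, Lower semicontinuity of quasiconvex bulk energies in $SBV$ and integral representation in dimension reduction, \emph{SIAM J. Math. Anal.} 39 (2008).

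\bibitem{BJ} J. M. Ball, R. D. James, Incompatible sets of gradients and metastability, \emph{Arch. Ration. Mech. Anal.} 218 (2015).

\bibitem{Be} J. Bevan, Singular minimizers of polyconvex functionals in $\R^{2\times2}$, \emph{Calc. Var. Partial Differential Equations} 23 (2005).

\bibitem{CL} M. Carriero, A. Leaci, $S^k$-valued maps minimizing the $L^p$ norm of the gradient with free discontinuities, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 18 (1991).

\bibitem{CCI} A. Chambolle, S. Conti, F. Iurlano, Approximation of functions with small jump sets and existence of strong minimizers of Griffith's energy, \emph{J. Math. Pures Appl.} 128 (2019).

\bibitem{CC} A. Chambolle, V. Crismale, Existence of strong solutions to the Dirichlet problem for the Griffith energy, \emph{Calc. Var. Partial Differential Equations} 58 (2019).

\bibitem{CFI} S. Conti, M. Focardi, F. Iurlano, Existence of strong minimizers for the Griffith static fracture model in dimension two, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 36 (2019).

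\bibitem{DCL} E. De Giorgi, M. Carriero, A. Leaci, Existence theorem for a minimum problem with free discontinuity set, \emph{Arch. Ration. Mech. Anal.} 108 (1989).

\bibitem{E} L. C. Evans, Quasiconvexity and partial regularity in the calculus of variations, \emph{Arch. Ration. Mech. Anal.} 95 (1986).

\bibitem{FF} I. Fonseca, N. Fusco, Regularity results for anisotropic image segmentation models, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 24 (1997).

\bibitem{Fr} M. Friedrich, A compactness result in $GSBV^p$ and applications to $\Gamma$-convergence for free discontinuity problems, \emph{Calc. Var. Partial Differential Equations} 58 (2019).

\bibitem{GG} M. Giaquinta, E. Giusti, On the regularity of the minima of variational integrals, \emph{Acta Math.} 148 (1982).

\bibitem{KM} J. Kristensen, G. Mingione, The singular set of Lipschitzian minima of multiple integrals, \emph{Arch. Ration. Mech. Anal.} 184 (2007).

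\bibitem{KT} J. Kristensen, A. Taheri, Partial regularity of strong local minimizers in the multi-dimensional calculus of variations, \emph{Arch. Ration. Mech. Anal.} 170 (2003).

\bibitem{La} C. Labourie, Uniform rectifiability of brittle fractures in linear elasticity, arXiv:2602.20381 (2026).

\bibitem{L} C. J. Larsen, On the representation of effective energy densities, \emph{ESAIM Control Optim. Calc. Var.} 5 (2000).

\bibitem{MoS} C. Mooney, O. Savin, Some singular minimizers in low dimensions in the calculus of variations, \emph{Arch. Ration. Mech. Anal.} 221 (2016).

\bibitem{MS} S. M\"uller, V. \v Sver\'ak, Convex integration for Lipschitz mappings and counterexamples to regularity, \emph{Ann. of Math.} 157 (2003).

\bibitem{N} J. Ne\v cas, Example of an irregular solution to a nonlinear elliptic system with analytic coefficients and conditions for regularity, in \emph{Theory of nonlinear operators}, Akademie-Verlag, Berlin, 1977.

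\bibitem{Sv} V. \v Sver\'ak, On Tartar's conjecture, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 10 (1993).

\bibitem{SY} V. \v Sver\'ak, X. Yan, Non-Lipschitz minimizers of smooth uniformly convex functionals, \emph{Proc. Natl. Acad. Sci. USA} 99 (2002).

\bibitem{Sz} L. Sz\'ekelyhidi, The regularity of critical points of polyconvex functionals, \emph{Arch. Ration. Mech. Anal.} 172 (2004).

\end{thebibliography}

\end{document}
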